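\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}

\title{Tight Oracle Complexity of Packing and Covering Linear Programs,\\ and a $1/\eps$ Solver for Mixed Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
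We determine, up to a constant factor, how many matrix-vector products a deterministic algorithm needs to $(1+\eps)$-approximate a packing or covering linear program. For $n\times n$ programs with $n\ge\eps^{-3}$, the answer is $\Theta\big(\frac1\eps(\frac{\log n}{\log\log n})^2\big)$. This improves both the upper and the lower bound of Diakonikolas and Kornowski, and it extends to rectangular programs. We also solve mixed packing-covering feasibility with $O(\eps^{-1}\log^3(mn/\eps))$ products. The solver is width-independent, has depth $\widetilde O(1/\eps)$, and has work nearly linear in the input size and in $1/\eps$. Its query bound is optimal up to a factor $(\log\log n)^3$. Finally, randomized algorithms need $\Omega(1/\eps)$ products already for pure programs.
\end{abstract}

\section{Introduction}

Packing and covering linear programs (LPs) are the LPs with nonnegative data and constraints that all point one way. They include the fractional versions of set cover and matching, and zero-sum games with nonnegative payoffs. Mixed packing-covering programs allow both kinds of constraints at once. Since the work of Luby and Nisan \cite{LN93}, the aim has been to solve such programs to multiplicative error $1+\eps$ in a small number of nearly-linear-time iterations. That number should be \emph{width-independent}: it should not depend on the magnitudes of the coefficients.

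For a decade, the best parallel solvers took $\widetilde O(1/\eps^2)$ iterations \cite{MRWZ16,DO17}. Diakonikolas and Kornowski \cite{DK26} recently solved an $m\times n$ packing LP and its dual with $O(\eps^{-1}\log n\log(mn/\eps))$ matrix-vector products. They also showed that deterministic algorithms need $\Omega(\eps^{-1}\log(1/\eps))$ products when $m=n=\mathrm{poly}(1/\eps)$. They end with two questions: to close the logarithmic gap, and to extend the algorithm to mixed programs. We answer both. It turns out that neither of their two bounds is the true complexity.

\subsection{Problem Setup and Main Results}

Let $A\in\R_+^{m\times n}$ have no zero rows or columns, and put
\[
\OPT=\max\{\one^\top x: A^\top x\le\one,\ x\ge0\}=\min\{\one^\top y: Ay\ge\one,\ y\ge0\}.
\]
The associated game has value $\val(A)=\min_{x\in\Delta_m}\max_{y\in\Delta_n}x^\top Ay=1/\OPT$, where $\Delta_k$ is the probability simplex. As in \cite{DK26}, an \emph{$\eps$-solution} is a pair $(x,y)\in\Delta_m\times\Delta_n$ with
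\[
\max_j(A^\top x)_j\le(1+\eps)\min_i(Ay)_i .
\]
After rescaling, such a pair gives $(1+\eps)$-approximate solutions of both LPs. A \emph{query} is an arbitrary pair of real vectors $(x,y)$, and its answer is $(A^\top x,Ay)$. Let $Q(m,n,\eps)$ be the least worst-case number of queries with which a deterministic algorithm finds an $\eps$-solution.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C_0$ such that, for all $m,n\ge3$ and $\eps\in(0,1)$ with $\min\{m,n\}\ge\max\{\eps^{-3},\log^{C_0}(mn)\}$,
\begin{equation}\label{eq:main}
Q(m,n,\eps)=\Theta\left(\frac1\eps\cdot\frac{\log m}{\log\log m}\cdot\frac{\log n}{\log\log(mn)}\right).
\end{equation}
The upper bound holds without the condition on $\min\{m,n\}$. The lower bound holds even for approximating $\OPT$, and hence for each of the two LPs separately.
\end{theorem}

The lower bound needs some condition on the dimensions, because $\min\{m,n\}$ queries reveal $A$. The algorithm does only $O(m+n)$ additional operations per query, so it also improves the work bound of \cite{DK26}. The next result shows that randomness cannot improve the exponent of $\eps$.

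\begin{theorem}\label{thm:rand}
For every sufficiently small $\eps$ there is $n\le\eps^{-9}$ with the following property. A randomized algorithm that finds an $\eps$-solution with probability at least $2/3$ on every positive $n\times n$ matrix makes $\Omega(1/\eps)$ queries in the worst case.
\end{theorem}

A \emph{mixed program} is a system $Py\le\one$, $Cy\ge\one$, $y\ge0$, with nonnegative $P,C$, with $n$ variables, and with $m$ constraints in total. An \emph{$\eps$-solver} either returns $y\ge0$ with $Cy\ge\one$ and $Py\le(1+\eps)\one$, or correctly reports that the system is infeasible. Queries go to the matrix $M$ obtained by stacking $P$ and $C$.

\begin{theorem}\label{thm:mixed}
Let $\eps\in(0,1)$.
\begin{enumerate}[label=(\roman*),nosep]
\item There is a deterministic $\eps$-solver that makes $O(\eps^{-1}\log^3(2mn/\eps))$ queries, with $O(m+n)$ additional operations per query. It has work $\widetilde O(\nnz(M)/\eps)$ and depth $\widetilde O(1/\eps)$. When it reports infeasibility, it supplies a Farkas certificate.
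\item If $m=n\ge\eps^{-3}$ and $n$ is sufficiently large, every deterministic $\eps$-solver makes $\Omega\big(\frac1\eps(\frac{\log n}{\log\log n})^3\big)$ queries in the worst case.
\end{enumerate}
\end{theorem}

In particular, mixed programs are strictly harder than pure ones in this model.

\subsection{Technical Overview}

\paragraph{Upper bound.}
Entropic extragradient steps converge at rate $1/\eps$ as long as the \emph{loads} $Ay$ and $A^\top x$ stay bounded. The algorithm of \cite{DK26} uses a regularizer that absorbs large loads. We keep the loads small instead. A row with large $(Ay)_i$ is covered with room to spare, so we freeze it. When some $(A^\top x)_j$ is large, we \emph{prune} $x$: we buy some of the overloaded columns, and pay for them with the resulting drop in the mass of $x$.

Pruning is the bottleneck, so the extragradient steps can afford loads as large as $\sqrt{\log m}$. This slack is used twice. Pruning is needed only after $x$ has grown by a polylogarithmic factor, and the amounts bought during a pruning can grow by a polylogarithmic factor per round. Each use saves one $\log\log$ factor.

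\paragraph{Lower bound.}
The instance of \cite{DK26} is a chain of $\Theta(1/\eps)$ stages. Within a stage, the sets of relevant rows and columns shrink together, by a constant factor per query. We shrink them at very different rates. The rows barely shrink while the algorithm searches one block of columns, which takes about $\log n$ queries. Only then do the rows shrink substantially, and the search restarts in a fresh block. The two logarithms therefore multiply.

\paragraph{Mixed programs.}
Here the right step size for a variable depends on the current weights of its constraints. We encode this dependence in one explicit convex potential, whose gradient is the current primal-dual point. Freezing and pruning then keep its Hessian under control. For the lower bound, the packing constraints allow a third search to be nested inside the other two.

\subsection{Related Work}

\paragraph{Pure programs.}
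Work $\widetilde O(\nnz(A)/\eps)$ was first achieved by sequential randomized methods \cite{AO19,WRM16}. Depth $\widetilde O(1/\eps)$ is due to \cite{DK26} and, for packing LPs, to the concurrent work \cite{CCGS26} described there. Our step is mirror-prox \cite{Nem04}, analyzed in local norms as in \cite{CJST19,KOS26}. Reading both solutions off cumulative sums of multiplicative weights follows \cite{You01,KY14}. Raising variables geometrically goes back to \cite{LN93,KMW06}. Our two-speed rule for doing so is modeled on the distributed vertex cover algorithm of \cite{BCS17}.

\paragraph{Mixed programs.}
Young gave $\widetilde O(\eps^{-4})$ depth \cite{You01} and $\widetilde O(\nnz(M)/\eps^2)$ sequential work \cite{You14}. The depth was reduced to $\widetilde O(\eps^{-3})$ in \cite{MRWZ16}. According to the account in \cite{DK26}, no nearly-linear-work solver had depth scaling better than $\eps^{-2}$. Boob, Sawlani and Wang \cite{BSW19} reach $1/\eps$ through Sherman's area convexity \cite{She17}, but lose a factor of the row sparsity. Our potential is a dual-side relative of the coupled regularizers of \cite{She17,BSW19,DK26}, and we use it in the manner of dual extrapolation \cite{Nes07}.

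\paragraph{Oracle lower bounds.}
General matrix games with additive error have complexity $\widetilde\Theta(\eps^{-2/3})$ \cite{KS26,KOS26}. The preprint \cite{WF26} extends the lower bound to randomized algorithms. We take from \cite{DK26}, which builds on \cite{KS26}, the telescoping chain of rank-one matrices, the banded base matrix, and the use of polytope vertices. The new ingredients are the unequal shrinking rates and their nesting. Our randomized bound hides pointers in the spirit of \cite{ACK19}, using Gaussian noise as in \cite{SER18,WF26}.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two halves of Theorem~\ref{thm:main}, and Section~\ref{sec:rand} proves Theorem~\ref{thm:rand}. Section~\ref{sec:mixed} treats mixed programs.

\section{Notation and Preliminaries}\label{sec:prelim}

Logarithms are natural unless a base is shown. Inequalities, exponentials, the product $\odot$ and the quotient $\oslash$ act entrywise on vectors. For $z\ge0$ we write $|z|=\one^\top z$. The vector $z_I$ agrees with $z$ on the set $I$ and is zero elsewhere. Work counts operations on real numbers, including exponentials and logarithms.

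\begin{fact}\label{fact:cs}
Let $M\ge0$, and let $x,y,s$ be positive vectors with $My\le\alpha\one$ and $M^\top x\le s$. For all real vectors $f,g$,
\[
\sum_ix_i(Mg)_i^2\le\alpha\sum_j\frac{s_j}{y_j}g_j^2,
\qquad
\sum_j\frac{y_j}{s_j}(M^\top f)_j^2\le\alpha\sum_i\frac{f_i^2}{x_i}.
\]
\end{fact}
\begin{proof}
By Cauchy--Schwarz, $(Mg)_i^2\le\alpha\sum_jM_{ij}g_j^2/y_j$ and $(M^\top f)_j^2\le s_j\sum_iM_{ij}f_i^2/x_i$. Now sum.
\end{proof}

\begin{fact}\label{fact:taylor}
If $\Lambda\ge1$ and $\alpha,\beta\le\log\Lambda$, then
$e^\beta-1-\beta e^\alpha\le\frac\Lambda2(\beta-\alpha)^2-\frac1{2\Lambda}(e^\alpha-1)^2$.
\end{fact}
\begin{proof}
With $r=e^\alpha$, the left side equals $[e^\beta-e^\alpha-e^\alpha(\beta-\alpha)]-[r\log r-r+1]$. Apply Taylor's theorem to each bracket.
\end{proof}

\section{Optimal Iterative Algorithm}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $a,b\ge16$ satisfy $a\ge\max\{\log m,\log b\}$ and $b\ge\max\{\log(n/\eps),\log a\}$. Algorithm~\ref{alg:pure} returns an $\eps$-solution after
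\[
O\Big(\frac{ab}{\eps\log a\,\log(ab)}\Big)
\]
queries. For each query it performs $O(m+n)$ further operations, in depth $O(\log(mn))$.
\end{theorem}

One may always take $a=\max\{16,\log m,\log\log(n/\eps)\}$ and $b=\max\{16,\log(n/\eps),\log\log m\}$. The next three subsections describe the ingredients, and Section~\ref{sec:together} combines them.

\begin{algorithm}[t]
\caption{Extragradient with pruning}\label{alg:pure}
\DontPrintSemicolon
Set $g=\log(ab)$, $\eta=\frac{g\log a}{250ab}$, $T=\lceil\frac{44}{\eps\eta}\rceil$, $\rho=a^{1/4}$, $R=\max\{a,b\}^{1/4}$, $W=2\rho^2$\;
Compute $\nu$ by Lemma~\ref{lem:init}. Set $x\gets\frac\nu m\one$, $y\gets\frac\nu n\one$, $X\gets0$, $Y\gets0$\;
\For{$t=1,\dots,T$}{
\lIf{$\|A^\top x\|_\infty>W$}{$(x,\lambda)\gets\textsc{Prune}(x,\frac{\nu}{nT},\rho,R)$ and $Y\gets Y+\lambda/a$}
Compute $\hat x,\hat y,x',y'$ by \eqref{eq:step} with $\eta_x=a\eta$ and $\eta_y=b\eta$\;
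$x\gets x'$,\quad $y\gets y'$,\quad $X\gets X+\eta\hat x$,\quad $Y\gets Y+\eta\hat y$\;
}
\Return{$X/|X|$ and $Y/|Y|$}
\end{algorithm}

\subsection{Pruning}

Let $x>0$, $\delta>0$ and $2\le\rho\le R$. The procedure $\textsc{Prune}(x,\delta,\rho,R)$ starts with $d=\delta\one$ and $\lambda=0$. While the set $H=\{j:(A^\top x)_j>2\rho\}$ is nonempty, it performs the following round.
\begin{enumerate}[nosep]
\item Set $d\gets d_H$, $\lambda\gets\lambda+d$, and $x^+=x\oslash(\one+Ad)$.
\item For each $j$, multiply $d_j$ by $R$ if $(A^\top(x-x^+))_j\le1/R$, and by $\rho$ otherwise. Set $x\gets x^+$.
\end{enumerate}
It returns the final $x$ and $\lambda$. A round takes $O(1)$ queries.

\begin{lemma}\label{lem:prune}
The output $(x',\lambda)$ satisfies
\[
A^\top x'\le2\rho\one,\qquad x'\ge x\odot e^{-A\lambda},\qquad |x'|+|\lambda|\le|x|+n\delta .
\]
With $L=\max\{0,\log(|x|/\delta)\}$, the number of rounds is at most
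$1+\min\big\{\frac L{\log\rho},\ \frac L{\log R}+R\|A^\top x\|_\infty\big\}$.
\end{lemma}
\begin{proof}
The first inequality is the stopping rule, and the second follows from $1+t\le e^t$.

Let $x^k$ and $H_k$ be the values at the start of round $k\ge0$. Let $d^k$ be the vector added to $\lambda$ in that round, and let $\ell^k=A^\top x^k$. The vectors $x^k$ decrease, so the sets $H_k$ are nested. Since $x^k-x^{k+1}=x^{k+1}\odot Ad^k$ and $d^{k+1}\le Rd^k$, we have
\begin{equation}\label{eq:prune}
|x^k|-|x^{k+1}|=\sum_jd_j^k\ell_j^{k+1},\qquad \ell^{k+1}-\ell^{k+2}\le R(\ell^k-\ell^{k+1}).
\end{equation}

Let $j\in H_{k+1}$, so that $\ell_j^{k+1}>2\rho$. If $d_j^{k+1}=\rho d_j^k$, then $d_j^{k+1}\le\frac12d_j^k\ell_j^{k+1}$. Otherwise $\ell_j^k-\ell_j^{k+1}\le1/R$. Then \eqref{eq:prune} gives $\ell_j^{k+2}\ge2\rho-1\ge2$, so $d_j^{k+1}\le\frac12d_j^{k+1}\ell_j^{k+2}$. In these bounds each term $d_j^k\ell_j^{k+1}$ is used at most twice. So for every round $k$ that is executed,
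\[
|d^1|+\dots+|d^k|\le|x^0|-|x^{k+1}|.
\]
As $|d^0|\le n\delta$, this proves the third inequality.

It also shows that $d_j^k\le|x^0|$ for $k\ge1$. For $j\in H_k$, the entry $d_j$ has been multiplied $k$ times, each time by at least $\rho$. So $k\le L/\log\rho$. At most $L/\log R$ of these multiplications were by $R$. Each of the others lowered $\ell_j$ by more than $1/R$, so there were at most $R\ell_j^0$ of them.
\end{proof}

\subsection{The Extragradient Step}

Given $x,y>0$ and step sizes $\eta_x,\eta_y>0$, call the rows in $I=\{i:(Ay)_i\le e^{\eta_y}\}$ \emph{active}. Define
\begin{equation}\label{eq:step}
\begin{aligned}
\hat x&=x_I\odot\exp(\eta_x(\one-Ay)),&\qquad \hat y&=y\odot\exp(\eta_y(A^\top x_I-\one)),\\
x'&=x\odot\exp(\eta_x(\one-A\hat y)_I),& y'&=y\odot\exp(\eta_y(A^\top\hat x-\one)).
\end{aligned}
\end{equation}
Thus $x'_i=x_i$ and $\hat x_i=0$ for $i\notin I$.

\begin{lemma}\label{lem:step}
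Let $W\ge1$ and $\Lambda=\exp(\eta_x+W\eta_y+1)$. If $A^\top x\le W\one$ and $W\eta_x\eta_y\Lambda^3\le1$, then
\[
x\odot\exp(\eta_x(\one-A\hat y))\le x'\le e^{\eta_x}x,
\qquad
\frac{|x'|-|x|}{\eta_x}+\frac{|y'|-|y|}{\eta_y}\le|\hat x|-|\hat y|.
\]
\end{lemma}
\begin{proof}
We have $\hat y\ge e^{-\eta_y}y$, so $(A\hat y)_i\ge1$ for $i\notin I$. This gives the first claim.

For each active row write $\hat x_i=x_ie^{\alpha_i}$ and $x_i'=x_ie^{\beta_i}$. For each column write $\hat y_j=y_je^{\bar\alpha_j}$ and $y_j'=y_je^{\bar\beta_j}$. All these exponents are at most $\log\Lambda$. The only case needing a check is
\[
\bar\beta_j\le W\eta_ye^{\eta_x}\le W\eta_y+W\eta_x\eta_ye^{\eta_x}\le W\eta_y+1 .
\]
Since $|\hat x|-|\hat y|=\hat x^\top(\one-A\hat y)+\hat y^\top(A^\top\hat x-\one)$, the left side of the second claim minus its right side equals
\begin{equation}\label{eq:diff}
\sum_{i\in I}\frac{x_i}{\eta_x}\big(e^{\beta_i}-1-\beta_ie^{\alpha_i}\big)+\sum_j\frac{y_j}{\eta_y}\big(e^{\bar\beta_j}-1-\bar\beta_je^{\bar\alpha_j}\big).
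\end{equation}
Let $U=\sum_{i\in I}(\hat x_i-x_i)^2/x_i$ and $V=\sum_j(\hat y_j-y_j)^2/y_j$. Fact~\ref{fact:cs}, applied to the active rows with $\alpha=\Lambda$ and $s=W\one$, gives
\[
\sum_{i\in I}x_i(\beta_i-\alpha_i)^2\le\eta_x^2\Lambda WV,\qquad\sum_jy_j(\bar\beta_j-\bar\alpha_j)^2\le\eta_y^2\Lambda WU.
\]
By Fact~\ref{fact:taylor}, the quantity \eqref{eq:diff} is therefore at most
\[
\frac{\Lambda^2W}2(\eta_xV+\eta_yU)-\frac1{2\Lambda}\Big(\frac U{\eta_x}+\frac V{\eta_y}\Big)\le0.\qedhere
\]
\end{proof}

\subsection{Initialization}

\begin{lemma}\label{lem:init}
With $O(1+b/a)$ queries one can find $\nu$ such that $\nu\le\OPT\le\nu\min\{n,e^{8a}\}$.
\end{lemma}
\begin{proof}
We maintain $\nu\le\OPT\le\alpha\nu$, starting from $\nu=\max_i1/(A\one)_i$ and $\alpha=n$. This start is valid because $\nu e_i$ is a feasible packing for the maximizing $i$, and $\nu\one$ is a feasible cover.

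While $\alpha>e^{8a}$, put $\gamma=\nu\sqrt\alpha$ and compute $(x',\lambda)=\textsc{Prune}(\gamma\one,\gamma/n,\alpha^{1/8},\alpha^{1/8})$. If some $x'_i\ge\gamma/e$, then the feasible packing $x'/(2\alpha^{1/8})$ shows that $\OPT\ge\nu\alpha^{1/4}$, and we multiply $\nu$ by $\alpha^{1/4}$. Otherwise $A\lambda\ge\one$ by Lemma~\ref{lem:prune}, so $\OPT\le|\lambda|\le(m+1)\gamma\le\nu\alpha^{3/4}$. In both cases we replace $\alpha$ by $\alpha^{3/4}$.

Since $m\le\alpha\le n$, this call takes $O(\log n/\log\alpha)$ rounds. These costs grow geometrically, and the last is $O(b/a)$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Step sizes.} The hypotheses give $g\le2\min\{a,b\}$. Writing $c=1/250$, we obtain
\[
\eta_x\le2c\log a,\qquad W\eta_y\le2cg,\qquad W\eta_x\eta_y=\frac{2c^2g^2\log^2a}{\sqrt a\,b}\le2c^2g^4e^{-g/2}.
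\]
Hence $W\eta_x\eta_y\Lambda^3\le2e^3c^2g^4e^{-g/4}\le1$, and Lemma~\ref{lem:step} applies to every step.

\emph{Invariants.} Let $\tau$ be $\eta$ times the number of steps taken so far, and let $\Phi=|x|/a+|y|/b$. By Lemmas~\ref{lem:prune} and~\ref{lem:step}, after each pruning and each step we have
\begin{equation}\label{eq:inv}
x\ge\frac\nu m\exp\big(a(\tau\one-AY)\big),\qquad
y=\frac\nu n\exp\big(b(A^\top X-\tau\one)\big),\qquad
\Phi+|Y|-|X|\le\OPT.
\end{equation}
For the last inequality, the left side starts at $\nu/a+\nu/b$. Steps do not increase it, and each of at most $T$ prunings adds at most $\nu/(aT)$.

Put $\phi=\max\{1,\Phi/\OPT\}$ and $D=10+\log\phi$. By Lemma~\ref{lem:init},
\[
mx_i/\nu\le m a\phi e^{8a}\le e^{aD},\qquad ny_j/\nu\le b\phi n^2\le e^{bD}.
\]
So \eqref{eq:inv} gives $AY\ge(\tau-D)\one$ and $A^\top X\le(\tau+D)\one$. By the definition of $\OPT$, these imply $|Y|\ge(\tau-D)\OPT$ and $|X|\le(\tau+D)\OPT$. The last part of \eqref{eq:inv} now gives $\phi\le1+2D=21+2\log\phi$. Thus $\phi\le28$ and $D\le14$ throughout.

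\emph{Accuracy.} At the end $\tau\ge44/\eps$ and $|X|\ge|Y|-\OPT\ge|Y|\,\frac{\tau-15}{\tau-14}$. Therefore
\[
\frac{\max_j(A^\top X)_j/|X|}{\min_i(AY)_i/|Y|}\le\frac{\tau+14}{\tau-14}\cdot\frac{|Y|}{|X|}\le\frac{\tau+14}{\tau-15}\le1+\eps .
\]

\emph{Queries.} The $T$ steps and the initialization are within the claimed bound. A pruning leaves the loads at most $W/\rho$, and a step multiplies them by at most $e^{\eta_x}$. So there are at most $1+T\eta_x/\log\rho=O(a/(\eps\log a))$ prunings. In each of them $|x|/\delta\le28an^2T$, so $L=O(b)$ in Lemma~\ref{lem:prune}.

If $a\ge b$, then $\log\rho\ge g/8$, and each pruning takes $O(b/g)$ rounds. If $a<b$, then $\log R\ge g/8$. A pruning that follows a step has $R\|A^\top x\|_\infty\le RWe^{\eta_x}\le2b^{3/4+2c}=O(b/g)$, so it too takes $O(b/g)$ rounds. A pruning before the first step takes $O(b/\log a)$ rounds, which is within the claimed bound because $g\le2a$.
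\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
If $\min\{m,n\}\le\sqrt{\log(mn)}/\eps$, read the whole matrix with $\min\{m,n\}$ queries. This is within the bound \eqref{eq:main}. Otherwise $n>1/\eps$ and $\log\min\{m,n\}>\frac12\log\log(mn)$, so Theorem~\ref{thm:upper} applies with $a=16\log m$ and $b=16\log n$.
\end{proof}

\section{Matching Oracle Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $J,\ell\ge1$ and $K\ge12$ be integers, and put $T=J(K+1)\ell$. Suppose that
\begin{equation}\label{eq:size}
m>4T^2K^{3(K+1)},\qquad n>4T^2(K\ell)^{3\ell}.
\end{equation}
For every deterministic algorithm there are positive matrices $A^-,A^+\in\R^{m\times n}$ that give the same answers to its first $T$ queries and satisfy
\[
\frac{\val(A^+)}{\val(A^-)}\ge\begin{cases}1+K/6,&J=1,\\ 1+1/(10J),&J\ge2.\end{cases}
\]
\end{theorem}

\subsection{Chains and Thinnings}

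Given vectors $v_0,\dots,v_T\in\R^m$ and $u_1,\dots,u_T\in\R^n$, define the \emph{chain}
\begin{equation}\label{eq:chain}
E_t=\sum_{k=1}^t(v_{k-1}-v_k)u_k^\top,\qquad E^-=E_T,\qquad E^+=E_T+v_Tu_T^\top .
\end{equation}
So $E^+$ is $E^-$ with $v_T$ replaced by zero. The adversary fixes $v_0$ and a matrix $B$ in advance. On receiving the $t$-th query $(x_t,y_t)$, it chooses $u_t\perp y_1,\dots,y_t$ and $v_t\perp x_1,\dots,x_t$, and answers according to $B+E_t$.

\begin{lemma}\label{lem:chain}
All $T$ answers are correct for both $B+E^-$ and $B+E^+$. If $x^\top v_t=1$ for $0\le t\le T$, then $x^\top E^-=0$. If $u_t^\top y=1$ for $1\le t\le T$, then $E^+y=v_0$.
\end{lemma}
\begin{proof}
The matrices $E^\pm-E_t$ are sums of terms $\pm v_ku_{k'}^\top$ with $k,k'\ge t$, and these vanish against $x_t$ and against $y_t$. The second claim is immediate from \eqref{eq:chain}, and the third telescopes.
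\end{proof}

A \emph{thinning} of a set $S_0$ with \emph{depths} $r_1,\dots,r_k>0$ is a sequence of vectors $w_1,\dots,w_k$ of the following kind. The vector $w_t$ is supported on $S_{t-1}$ and has entries in $[-r_t,1]$, and $S_t=\{i:w_t(i)=1\}$. The elements of $S_k$ are the \emph{survivors}. Thus each coordinate in $S_0$ equals $1$ for a while, takes at most one other value, and is zero from then on.

\begin{lemma}\label{lem:thin}
A thinning can be chosen online so that each $w_t$ is orthogonal to any $T$ vectors known at that time, and
$|S_k|\ge|S_0|\prod_t\frac{r_t}{1+r_t}-k(T+1)$.
\end{lemma}
\begin{proof}
Consider the vectors in $[-r_t,1]^{S_{t-1}}$ that are orthogonal to the given vectors and to $\one$. They form a polytope containing $0$. Let $w_t$ be a vertex. At most $T+1$ of its coordinates lie strictly between $-r_t$ and $1$. Since the coordinates sum to zero, at least a fraction $r_t/(1+r_t)$ of them exceed $-r_t$. So $|S_t|\ge\frac{r_t}{1+r_t}|S_{t-1}|-(T+1)$, and we iterate.
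\end{proof}

The next lemma keeps the entries of a chain from being too negative. It lets one side have large depth, and so shrink slowly, provided the other side has small depth.

\begin{lemma}\label{lem:sign}
Let $\alpha_0,\dots,\alpha_k\in[-r,1]$ satisfy $\alpha_0-\alpha_t\ge-\gamma$ for all $t\ge0$. Let $\beta_1,\dots,\beta_k$ be the values of one coordinate in a thinning with depths at most $\xi$. Then
$\sum_{t=1}^k(\alpha_{t-1}-\alpha_t)\beta_t\ge-\gamma-\xi(1+r)$.
\end{lemma}
\begin{proof}
The sequence $\beta$ has the form $(1,\dots,1,\omega,0,\dots,0)$, with $\omega\in[-\xi,1]$ in some position $t$. The sum equals $(\alpha_0-\alpha_{t-1})+\omega(\alpha_{t-1}-\alpha_t)$. If $\omega\ge0$, this is a convex combination of $\alpha_0-\alpha_{t-1}$ and $\alpha_0-\alpha_t$. If $\omega<0$, the second term is at least $-\xi(1+r)$.
\end{proof}

\subsection{Hard Instance Family}\label{sec:family}

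Divide the $T$ steps into $J$ \emph{stages}, and each stage into $K+1$ \emph{phases} of $\ell$ steps. Split the rows as evenly as possible into blocks $\cR_1,\dots,\cR_J$, one per stage, and put $\cR_0=\cR_J$. Split the columns as evenly as possible into one block per phase. Let $\cC_p$ be the union of the column blocks of stage $p$. The \emph{height} $h$ of a phase is $1$ if it is the first of its stage, and $K$ otherwise.

The adversary sets $v_0=\one/J$ and uses Lemma~\ref{lem:thin} as follows.
\begin{itemize}[nosep]
\item The vectors $v_t$ of stage $p$ form a thinning of $\cR_p$. The depth is $K^{-2}$ at the last step of each phase, and $\ell$ at all other steps.
\item The vectors $u_t/h$ of a phase form a thinning of its column block, with depth $\xi=K^{-2}/(1+\ell)$.
\end{itemize}
Let $\kappa=0$ if $J=1$, and $\kappa=2$ otherwise. The two instances are $A^\pm=B+E^\pm$, where
\[
B=\frac3{KJ}\one\one^\top+\kappa\sum_{p=1}^J(\one_{\cR_{p-1}}+\one_{\cR_p})\one_{\cC_p}^\top .
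\]

\begin{lemma}\label{lem:survive}
Every block contains a survivor.
\end{lemma}
\begin{proof}
For a row block, the product in Lemma~\ref{lem:thin} is at least $1/(e(1+K^2))\ge K^{-3}$ per phase. For a column block, it is at least $1/(1+K^2(1+\ell))\ge(K\ell)^{-3}$ per step. A thinning of length $k$ acts on a row block of size at least $mk/(2T)$, or on a column block of size at least $nk/(2T)$. Since $k(T+1)\le2kT$, the claim follows from \eqref{eq:size}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{lemma}\label{lem:positive}
All entries of $A^-$ and $A^+$ are positive.
\end{lemma}
\begin{proof}
Fix a row $i$ and a column $j$. Let the phase of $j$ lie in stage $p$ and consist of the steps $t_0+1,\dots,t_0+\ell$. Put $\alpha_t=v_{t_0+t}(i)$ and $\beta_t=u_{t_0+t}(j)/h$, replacing $v_T$ by zero in the case of $E^+$. Then $E^\pm_{ij}=h\sum_t(\alpha_{t-1}-\alpha_t)\beta_t$. By Lemma~\ref{lem:sign},
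\begin{equation}\label{eq:entry}
E^\pm_{ij}\ge-h(\gamma+K^{-2})
\end{equation}
for any $\gamma$ such that $\alpha_0-\alpha_t\ge-\gamma$ for all $t$. There are three cases.

\emph{The phase is not the first of its stage.} The entry vanishes unless $i\in\cR_p$. In that case either $\alpha_0=1$, or $\alpha_0\ge-K^{-2}$ and all later $\alpha_t$ vanish. So we may take $\gamma=K^{-2}$. The entry is then at least $-2/K$, while $B_{ij}\ge3/K$.

\emph{The phase is the first of a stage $p\ge2$.} The entry vanishes unless $i\in\cR_{p-1}\cup\cR_p$. For $i\in\cR_p$ we have $\alpha_0=0$. For $i\in\cR_{p-1}$ we have $\alpha_0\ge-K^{-2}$, and all later $\alpha_t$ vanish. So we may take $\gamma=1$. As $h=1$, the entry exceeds $-2$, while $B_{ij}>2$.

\emph{The phase is the very first.} Now $h=1$ and $\alpha_0=1/J$. If $i\notin\cR_1$, the entry is $\beta_1/J\ge-\xi/J$, while $B_{ij}\ge3/(KJ)$. If $i\in\cR_1$, we may take $\gamma=1-1/J$. The entry is then at least $-K^{-2}>-B_{ij}$ when $J=1$, and it exceeds $-2>-B_{ij}$ when $J\ge2$.
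\end{proof}

Choose one survivor in each block. Let $x^*$ be the indicator vector of the chosen rows. Let $y^*$ put mass $1/h$ on the chosen column of each phase. Then $|x^*|=J$, and $y^*$ has mass $2$ on each $\cC_p$. Moreover $x^{*\top}v_t=1$ and $u_t^\top y^*=1$ for every $t$. With $\mu=3/K+2\kappa$, Lemma~\ref{lem:chain} gives
\begin{equation}\label{eq:values}
x^{*\top}A^-=x^{*\top}B=\mu\one^\top,\qquad A^+y^*=By^*+v_0=(2\mu+1/J)\one .
\end{equation}
Hence $\val(A^-)\le\mu/J$ and $\val(A^+)\ge(2\mu+1/J)/(2J)$. The ratio of the two values is at least $1+1/(2\mu J)$. Since $\mu=3/K$ for $J=1$, and $\mu\le5$ always, Theorem~\ref{thm:lower} follows. \qed

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Take $J=\lfloor1/(20\eps)\rfloor$ if $\eps\le1/40$, and $J=1$ otherwise. Take
\[
K=\Big\lfloor\frac{\log m}{50\log\log m}\Big\rfloor,\qquad\ell=\Big\lfloor\frac{\log n}{50\log\log(mn)}\Big\rfloor .
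\]
For large $C_0$, the hypothesis gives $K\ge12$ and $\ell\ge1$. So $T$ has the order stated in \eqref{eq:main}.

We check \eqref{eq:size}. From $K\le\log m$ and $K\ell\le\log^2(mn)$ we get $K^{3(K+1)}\le m^{1/8}$ and $(K\ell)^{3\ell}\le n^{1/8}$. Also $T\le\log^2(mn)/\eps\le\min\{m,n\}^{1/3+2/C_0}$, so $4T^2\le\min\{m,n\}^{3/4}$ for large $C_0$.

Thus $T$ queries cannot distinguish two matrices whose values differ by a factor of at least $1+2\eps$. On the other hand, given an $\eps$-solution $(x,y)$, one more query yields $\min_i(Ay)_i\in[\val(A)/(1+\eps),\val(A)]$, which does distinguish them. So does the objective value of a $(1+\eps)$-approximate solution of either LP.
\end{proof}

\begin{remark}
The case $J=1$ shows that even approximating $\OPT$ within a factor $o(\log m/\log\log m)$ takes $\Omega\big(\frac{\log m\log n}{\log\log m\,\log\log(mn)}\big)$ queries.
\end{remark}

\subsection{Randomized Algorithms}\label{sec:rand}

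We use a standard consequence of rotation invariance; see \cite{SER18} or \cite[Section 5]{WF26}. Suppose a matrix $G$ of independent standard Gaussians is queried adaptively. Conditioned on the transcript, the block of $G$ on the orthogonal complements of the left and right queries is again standard Gaussian.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Let $J=\lfloor1/(4\eps)\rfloor$, $N=J^8$ and $n=JN$. Split the rows into blocks $\cR_t$ and the columns into blocks $\cC_t$, for $t\in[J]$, all of size $N$. Choose $i_t\in\cR_t$ and $j_t\in\cC_t$ uniformly and independently. Form the chain \eqref{eq:chain} of length $J$ with $v_0=\one/J$, $v_t=e_{i_t}$ and $u_t=e_{j_t}$. Put
\[
B=\frac1J\one\one^\top+\sum_t\one_{\cR_t}\one_{\cC_t}^\top,\qquad A^\pm=B+E^\pm+\zeta G,\qquad\zeta=J^{-3}.
\]
The entries of $B+E^\pm$ are at least $1/J$. For $x^*=\sum_te_{i_t}$ and $y^*=\sum_te_{j_t}$, we have $x^{*\top}(B+E^-)=2\one^\top$ and $(B+E^+)y^*=(2+1/J)\one$. With probability $1-o(1)$ as $J\to\infty$, all entries of $\zeta G$ are at most $0.1/J^2$ in absolute value. In that event both matrices are positive, and
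\[
\val(A^-)\le\frac2J+\frac{0.1}{J^2}<\frac1{1+\eps}\Big(\frac2J+\frac{0.9}{J^2}\Big)\le\frac{\val(A^+)}{1+\eps}.
\]
So a correct algorithm, with one more query, distinguishes $A^+$ from $A^-$ with advantage $1/3-o(1)$. We show that this is impossible with $J-1$ one-sided products, which proves the theorem.

Fix the algorithm's random bits. We may assume that each query is a unit vector orthogonal to all earlier queries on its side. Let $\mathbb P^\pm$ be the joint law of the indices $(i_k,j_k)_k$ and the transcript on input $A^\pm$. Suppose the $t$-th query is a right query $y$, and let $\Pi$ project onto the orthogonal complement of the earlier left queries. The only new information is $\Pi A^\pm y$. Given the indices and the past, it has law $N(\Pi(B+E^\pm)y,\zeta^2\Pi)$. Left queries are symmetric.

Let $\mathbb Q$ be the law obtained by using $E_t$ in place of $E^\pm$ in the $t$-th of these conditional laws, for every $t$. Under $\mathbb Q$, the $t$-th query is independent of $(i_k,j_k)_{k\ge t}$. Moreover, for $1\le t<J$,
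\[
\|(E^\pm-E_t)y\|_2^2\le4\sum_{k\ge t}y(j_k)^2,\qquad\|(E^\pm-E_t)^\top x\|_2^2\le4\sum_{k\ge t}x(i_k)^2 .
\]
For the $t$-th query, the relevant right side has $\mathbb Q$-expectation at most $4/N$. The chain rule for relative entropy gives $\mathrm{KL}(\mathbb Q\,\|\,\mathbb P^\pm)\le2J/(N\zeta^2)=2/J$. By Pinsker's inequality, $\mathbb P^+$ and $\mathbb P^-$ are within total variation distance $2/\sqrt J=o(1)$.
\end{proof}

\section{Mixed Packing-Covering Programs}\label{sec:mixed}

We prove Theorem~\ref{thm:mixed}(i) in Sections~\ref{sec:pot}--\ref{sec:mixedproof}, and part (ii) in Section~\ref{sec:mixedlower}.

For part (i), assume $\eps\le1/2$. It suffices to achieve error $O(\eps)$. We first simplify the instance with $O(1)$ queries. A variable whose column of $P$ is zero can be made arbitrarily large, so we delete it together with the covering rows in which it appears. We rescale the remaining variables so that $P^\top\one=\one$. We then delete the covering rows whose sum exceeds $n/\eps$. Adding $\eps/n$ to each variable at the end satisfies these rows and raises $Py$ by at most $\eps\one$. An infeasibility certificate for the reduced system extends by zeros. All row sums of $M$ are now at most $n/\eps$.

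Let $\sigma_i=1$ for packing rows and $\sigma_i=-1$ for covering rows, and let $\Sigma=\diag(\sigma)$. The system reads $\Sigma(My-\one)\le0$, $y\ge0$. A vector $X\ge0$ with $M^\top\Sigma X\ge0$ and $\sigma^\top X<0$ certifies infeasibility, since a feasible $y$ would give $0\le X^\top\Sigma My\le\sigma^\top X$.

\subsection{The Potential}\label{sec:pot}

Let $q=1+\lceil\log_2(mn/\eps)\rceil\ge2$. A \emph{state} is a pair $\omega=(\theta,s)\in\R^m\times\R^n_{>0}$. It determines the vectors
\[
w=e^\theta,\qquad c=M^\top w,\qquad z_j=(c_j/s_j)^q,\qquad y_j=(c_j/s_j)^{q+1},\qquad x=w\odot\big(\one+\tfrac{q+1}qMz\big).
\]
Define
\[
\Phi(\theta,s)=|w|+\frac1q\sum_j\frac{c_j^{q+1}}{s_j^q}.
\]
Differentiating gives $\nabla\Phi=(x,-y)$. The second derivative in a direction $(\alpha,\beta)$ is
\begin{equation}\label{eq:hess}
\sum_ix_i\alpha_i^2+(q+1)\sum_jc_jz_j\Big(\frac{(M^\top(w\odot\alpha))_j}{c_j}-\frac{\beta_j}{s_j}\Big)^2 .
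\end{equation}
In particular, $\Phi$ is convex.

\subsection{One Step}

Fix a state $\omega$ with $Py\le2\one$. The set of active rows $I=\{i:(My)_i\le2\}$ then contains all packing rows. Keeping $I$ fixed, define for any state $\tilde\omega$, with associated vectors $\tilde x,\tilde y$,
\[
F(\tilde\omega)=\big((\Sigma(M\tilde y-\one))_I,\ M^\top\Sigma\tilde x_I\big).
\]
The step is
\begin{equation}\label{eq:mstep}
\hat\omega=\omega+\eta F(\omega),\qquad\omega'=\omega+\eta F(\hat\omega),\qquad\text{where }\eta=\frac1{2\Lambda},\quad\Lambda=C_1q .
\end{equation}

\begin{lemma}\label{lem:mstep}
If the absolute constant $C_1$ is large enough, then $\hat\omega$ and $\omega'$ are states. The vectors $\hat x,\hat y$ associated with $\hat\omega$ satisfy $\hat y\ge y/2$ and
\[
\Phi(\omega')\le\Phi(\omega)-\eta\,\sigma^\top\hat x_I .
\]
\end{lemma}
\begin{proof}
\emph{Bounds at $\omega$.} We have $y_j\le|y|=\one^\top Py\le2m\le2^{q+1}$, so $c\le2s$. Considering the cases $c_j/s_j\ge1/2$ and $c_j/s_j<1/2$ gives $z_j\le2y_j+2^{-q}$. Hence $(Mz)_i\le5$ and $x_i=O(w_i)$ for $i\in I$.

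\emph{A stable box.} From now on, we regard $\Phi$ as a function of the coordinates $(\theta_i)_{i\in I}$ and $s$ only. Let $\mathcal B$ be the box of states with $|\tilde\theta_i-\theta_i|\le\frac1{10q}$ for $i\in I$ and $|\tilde s_j-s_j|\le\frac{s_j}{10q}$ for all $j$. On $\mathcal B$, the entries of $w,c,s,z,y,x$ stay within a factor $2$ of their values at $\omega$. So on $\mathcal B$ the $\theta$-entries of $F$ are $O(1)$, and its $j$-th $s$-entry is $O(c_j)=O(s_j)$. For large $C_1$, it follows that $\hat\omega\in\mathcal B$, and then that $\omega'\in\mathcal B$. This gives $\hat y\ge y/2$.

Define a norm and its dual, using the values at $\omega$:
\[
\|(\alpha,\beta)\|^2=\sum_{i\in I}w_i\alpha_i^2+\sum_j\frac{y_j}{s_j}\beta_j^2,\qquad
\|(f,g)\|_*^2=\sum_{i\in I}\frac{f_i^2}{w_i}+\sum_j\frac{s_j}{y_j}g_j^2 .
\]
At any state, $(M^\top(w\odot\alpha))_j^2\le c_j\sum_iM_{ij}w_i\alpha_i^2$ and $c_jz_j=s_jy_j$. So \eqref{eq:hess} is at most
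\[
\sum_{i\in I}\big(x_i+2(q+1)w_i(Mz)_i\big)\alpha_i^2+2(q+1)\sum_j\frac{y_j}{s_j}\beta_j^2 .
\]
For large $C_1$, the second derivative of $\Phi$ is therefore at most $\Lambda\|(\alpha,\beta)\|^2$ throughout $\mathcal B$.

\emph{Two estimates.} Let
\[
D(\tilde\omega)=\Phi(\tilde\omega)-\Phi(\hat\omega)-\langle\nabla\Phi(\hat\omega),\tilde\omega-\hat\omega\rangle\ge0,
\qquad
v=(f,g)=\nabla D(\omega)=\big((x-\hat x)_I,\ \hat y-y\big).
\]
Then $\omega'-\hat\omega=\eta\big((\Sigma Mg)_I,-M^\top\Sigma f\big)$. Apply Fact~\ref{fact:cs} to the active rows, on which $My\le2\one$ and $M^\top w_I\le2s$. It gives $\|\omega'-\hat\omega\|\le2\eta\|v\|_*$. Hence
\[
D(\omega')\le\frac\Lambda2\|\omega'-\hat\omega\|^2\le\frac{\|v\|_*^2}{2\Lambda}.
\]
Next let $\bar\omega=\omega-\frac1\Lambda(f\oslash w,\ g\odot s\oslash y)$. Since $|f_i|=O(w_i)$ and $|g_j|\le y_j$, this point lies in $\mathcal B$ for large $C_1$. So
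\[
0\le D(\bar\omega)\le D(\omega)-\langle v,\omega-\bar\omega\rangle+\frac\Lambda2\|\bar\omega-\omega\|^2=D(\omega)-\frac{\|v\|_*^2}{2\Lambda}.
\]
Together these give $D(\omega')\le D(\omega)$, that is,
\[
\Phi(\omega')-\Phi(\omega)\le\eta\langle\nabla\Phi(\hat\omega),F(\hat\omega)\rangle
=\eta\big(\hat x_I^\top\Sigma(M\hat y-\one)-\hat y^\top M^\top\Sigma\hat x_I\big)=-\eta\,\sigma^\top\hat x_I.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mixed}(i)}\label{sec:mixedproof}

\begin{algorithm}[t]
\caption{Mixed packing-covering solver, for the simplified instance}\label{alg:mixed}
\DontPrintSemicolon
Set $\Gamma=1+mn/\eps$ and $T=\lceil C_2q^2/\eps\rceil$\;
$\theta\gets0$,\quad $s\gets\Gamma\one$,\quad $Y\gets0$,\quad $X_i\gets\Gamma$ on packing rows and $X_i\gets0$ on covering rows\;
\For{$t=1,\dots,T$}{
$\delta\gets1$\;
\While(\tcp*[f]{pruning; $y$ is recomputed from $(\theta,s)$}){$H=\{i:(Py)_i>2\}\ne\emptyset$}{
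$X\gets X+\delta\one_H$,\quad $s\gets s+\delta P^\top\one_H$,\quad $\delta\gets2\delta$\;
}
Take the step \eqref{eq:mstep}. Set $(\theta,s)\gets\omega'$,\quad $X\gets X+\eta\hat x_I$,\quad $Y\gets Y+\eta\hat y$\;
\lIf{$\sigma^\top X<0$}{\Return{``infeasible'', with certificate $X$}}
}
\Return{$Y/((1-\eps)\eta T)$}
\end{algorithm}

The solver is Algorithm~\ref{alg:mixed}. Let $\tau$ be $\eta$ times the number of steps taken so far, and put $Z=m+(m+n)\Gamma+mT$. We claim that, after each pruning loop and each step,
\begin{equation}\label{eq:minv}
s=M^\top\Sigma X,\qquad\theta\ge\Sigma(MY-\tau\one),\qquad\Phi+\sigma^\top X\le Z .
\end{equation}
The first relation holds by construction. For the second, active rows are updated by exactly the increment of the right side. An inactive row is a covering row with $(M\hat y)_i\ge1$, so for it the right side does not increase.

For the third relation, initially $c\le s$. So $\Phi\le m+n\Gamma$ and $\sigma^\top X\le m\Gamma$. By Lemma~\ref{lem:mstep}, steps do not increase $\Phi+\sigma^\top X$. Now consider a pruning loop, with sets $H_0,H_1,\dots$. They are nested, because $s$ increases while $c$ stays fixed. Round $k$ raises $\sigma^\top X$ by $2^k|H_k|$. Let $y^{k+1}$ be the vector $y$ after this round. By convexity, the round lowers $\Phi$ by at least
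\[
2^k\sum_{i\in H_k}(Py^{k+1})_i\ge2^{k+1}|H_{k+1}|.
\]
So each round pays for the next one, and the whole loop adds at most $|H_0|\le m$ to $\Phi+\sigma^\top X$. This proves \eqref{eq:minv}.

We have $\log Z=O(q+\log C_2)$ and $\eps\eta T\ge C_2q/(2C_1)$. Fix $C_2$ so large that $\log Z\le\eps\eta T$.

If the algorithm returns a certificate, it is valid, because $X\ge0$ and $M^\top\Sigma X=s>0$. Until that happens, $\sigma^\top X\ge0$, and so $\Phi\le Z$. This has two consequences. First, round $k\ge1$ of a pruning loop occurs only if $2^k\le Z$. So each loop has $O(q)$ rounds, and the total number of queries is $O(qT)=O(q^3/\eps)$. Second, $\theta_i\le\log Z\le\eps\tau$ at the end. By \eqref{eq:minv},
\[
PY\le(1+\eps)\tau\one,\qquad CY\ge(1-\eps)\tau\one .
\]
So the output satisfies the covering constraints, and satisfies the packing constraints within $1+O(\eps)$. Apart from the queries, the algorithm uses only entrywise operations and sums. This gives the stated work and depth. \qed

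\subsection{Proof of Theorem~\ref{thm:mixed}(ii)}\label{sec:mixedlower}

Choose $J$ as in the proof of Theorem~\ref{thm:main}. Put $K=\ell=k=\lfloor\log n/(100\log\log n)\rfloor$ and $\xi=k^{-6}$. Let $\lfloor n/2\rfloor$ of the rows be covering rows. For them and for the columns, keep the stages, phases, steps, blocks and heights of Section~\ref{sec:family}. Keep also the matrix $B$, the number $\mu$, and the rule for choosing $v_t$.

Split the packing rows evenly into one block per step. Let $\cR'_p$ be the union of these blocks over the $h'=k(k+1)$ steps of stage $p$, and put $B'=\mu\sum_p\one_{\cR'_p}\one_{\cC_p}^\top$.

Step $t$ now lasts $k+1$ queries. During them the adversary chooses, in this order, the alternating column and row vectors
\[
u_{t,0},\ \ h'w_{t,1},\ \ u_{t,1},\ \ \dots,\ \ h'w_{t,k},\ \ u_{t,k},\ \ v_t .
\]
The vectors $w_{t,1},\dots,w_{t,k}$ form a thinning of the packing block of step $t$, with depth $\xi$. The vectors $u_{t,r}/h$ of a phase form a thinning of its column block. Their depth is $\xi$ for $r\in\{0,k\}$, and $k$ otherwise.

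This is a chain of length $T'=Jk(k+1)^2=\Theta(k^3/\eps)$. In every thinning, the product in Lemma~\ref{lem:thin} is at least $k^{-13k}\ge n^{-0.13}$. Also $T'\le n^{1/3}\log^3n$. So for large $n$ every block has a survivor, as in Lemma~\ref{lem:survive}.

Apply Lemma~\ref{lem:chain} to the matrix that stacks $C$ and $-P$, with base matrix stacking $B$ and $-B'$. It shows that $T'$ queries cannot distinguish $(P,C^-)$ from $(P,C^+)$, where
\[
C^-=B+\sum_t\big(v_{t-1}u_{t,0}^\top-v_tu_{t,k}^\top\big),\qquad
P=B'+h'\sum_t\sum_{r=1}^kw_{t,r}(u_{t,r-1}-u_{t,r})^\top,
\]
and $C^+$ is $C^-$ with the last $v_t$ replaced by zero.

\emph{Nonnegativity of $P$.} An entry of $P-B'$ vanishes unless its row $i$ and its column $j$ belong to the same stage. Let $t$ be the step of row $i$. Lemma~\ref{lem:sign} applies with $\alpha_r=u_{t,r}(j)/h$, $\beta_r=w_{t,r}(i)$ and $\gamma=\xi$. So the entry is at least $-hh'\xi(k+2)\ge-1/k\ge-\mu$.

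\emph{Nonnegativity of $C^\pm$.} Fix $i,j$, and define $\alpha_0,\dots,\alpha_k$ and $\gamma$ as in Lemma~\ref{lem:positive}. In each case of that lemma we also have $\alpha_0\ge-\gamma$. Over the steps of its phase, the pair $(u_{t,0}(j),u_{t,k}(j))/h$ equals $(1,1)$ for a while. It then equals $(\omega,0)$ or $(1,\omega)$ once, with $\omega\in[-\xi,1]$, and vanishes afterwards. By telescoping,
\[
(C^\pm-B)_{ij}=h(\alpha_0-\omega'\alpha_{t'})\qquad\text{for some $t'$ and some $\omega'\in[-\xi,1+\xi]$.}
\]
This is at least $-h(\gamma+\xi k)$, so \eqref{eq:entry} still holds. For the very first phase and $i\notin\cR_1$, the entry is $u_{1,0}(j)/J\ge-\xi/J$. The case analysis of Lemma~\ref{lem:positive} therefore goes through unchanged.

\emph{The gap.} Define $x^*$ and $y^*$ as before. Let $p^*$ put mass $1/h'$ on one survivor of each packing block, so that $|p^*|=|x^*|=J$. The vector $(x^*,p^*)$ has inner product $1$ with every row vector of the chain. Lemma~\ref{lem:chain} gives
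\[
x^{*\top}C^--p^{*\top}P=x^{*\top}B-p^{*\top}B'=0,\qquad C^+y^*=(2\mu+1/J)\one,\qquad Py^*=2\mu\one .
\]
By the first identity, $\min_i(C^-y)_i\le\max_i(Py)_i$ for every $y\ge0$. Let $\chi=1+1/(2\mu J)>1+\eps$. Then the system $(\chi P,C^+)$ is feasible, whereas no $y\ge0$ satisfies $C^-y\ge\one$ and $\chi Py\le(1+\eps)\one$. An $\eps$-solver must answer differently on these two systems, so it needs more than $T'$ queries. \qed

\section{Conclusion}

The deterministic matrix-vector complexity of packing and covering LPs is now known up to a constant factor, once the dimensions exceed a fixed polynomial in $\log(mn)/\eps$. Mixed programs admit the same linear dependence on $1/\eps$, and they require essentially one more logarithm. Three questions remain. Our bounds for mixed programs differ by a factor $(\log\log n)^3$. Our randomized lower bound has no logarithmic factors, and we do not know whether randomness can remove any. Finally, we have not determined the complexity in dimensions below the range of Theorem~\ref{thm:main}.

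\end{document}
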